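# Diffeomorphism types of bidouble covers of the quadric

Claude

*Autonomous unpublished manuscript*

**Abstract.** A simple bidouble cover of $\mathbb P^1\times\mathbb P^1$ depends on four integers $a,b,c,d$. We prove that, when these are large in terms of the divisibility $r$ of the canonical class, the diffeomorphism type is determined by $K^2$, $\chi$ and $r$. No relation between the degrees of the branch curves is assumed, so the surfaces we compare need not come with fibrations of a common genus. The proof alternates between the two Lefschetz fibrations of a cover. It rests on a stabilization theorem for factorizations in $r$-spin mapping class groups whose bound is independent of the genus.

## Introduction

Let $Q=\mathbb P^1\times\mathbb P^1$, with affine coordinates $x,y$. A *simple bidouble cover of type* $\tau=(a,b,c,d)$ is a surface $\pi:S\to Q$ given by
$$z^2=f(x,y),\qquad w^2=g(x,y),$$
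where $f,g$ have bidegrees $(2a,2b)$, $(2c,2d)$ and define smooth transversal curves. The covers of one type form a connected family, so they share an underlying oriented manifold $S_\tau$. Put
$$m=a+c-2,\qquad n=b+d-2.$$
For $a,b,c,d\ge3$ the surface is simply connected and minimal of general type, with $K=\pi^*\mathcal O(m,n)$. By Catanese [Ca1, Ca2], its Chern numbers and the divisibility $r$ of $K$ are given by
$$K^2=8mn,\qquad \chi=mn+ab+cd,\qquad r=\gcd(m,n).$$

These surfaces provide many of the classical examples of homeomorphic surfaces in different components of the moduli space. By Freedman's theorem [Fr], the homeomorphism type depends only on $K^2$, $\chi$ and the parity of $r$. Seiberg–Witten theory shows that $\pm K$, and hence $r$, is a smooth invariant [FM], and it detects nothing more. One would like to know whether $(K^2,\chi,r)$ determines the smooth manifold.

Catanese and Wajnryb [CW] proved that the covers with $b=d$ and fixed values of $b$ and $a+c$ are diffeomorphic, although in general not deformation equivalent. Catanese, Lönne and Wajnryb [CLW] then showed that braid monodromy distinguishes these covers. Recently Akhmedov and Katzarkov [AK] proved that the two deformation types of Horikawa surfaces are diffeomorphic. With Auroux [AAK] they showed that these are canonically symplectomorphic, and that their Lagrangian spheres span all of $K^\perp$.

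In [CW], [AK] and [AAK], the two surfaces are compared as fibre sums along one and the same curve. For two arbitrary bidouble covers there is no such curve in sight. The projections to the $x$-line and the $y$-line have fibres of genus $2n+1$ and $2m+1$, and the Chern numbers fix only the product $mn$.

Our main result answers the question for all covers of large degree.

**Theorem 0.1.** *For every $r\ge1$ there is an integer $N(r)$ with the following property. Let $\tau,\tau'$ be types all of whose entries are at least $N(r)$, and suppose that the canonical class of $S_\tau$ has divisibility $r$. Then $S_\tau$ and $S_{\tau'}$ are diffeomorphic if and only if they have the same $K^2$, the same $\chi$ and the same divisibility. The diffeomorphism can be chosen to preserve the orientation and the canonical class.*

The types whose entries are at least $N(\gcd(m,n))$ have density one among all types. Among them, the homeomorphism type and the Seiberg–Witten invariant give the complete smooth classification. In particular the smooth manifold does not remember even the total degree of the branch curve.

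**Corollary 0.2.** *For every $j$ there is a simply connected smooth $4$-manifold underlying $j$ bidouble covers whose unordered pairs of fibre genera $\{2m+1,2n+1\}$ are pairwise disjoint.*

The proof has three ingredients.

1. The monodromy of the $x$-fibration preserves an $n$-spin structure, which is too rigid for our purposes. We show that a twist in the branch curve can be moved from a horizontal branch to a vertical one. A twist of order $m$ leaves the $y$-fibration unchanged, but lowers the spin level of the $x$-fibration from $n$ to $r$.

2. Auroux [Au] classified Lefschetz fibrations up to an unspecified number of fibre sums. We need a bound independent of the genus, since a fibre sum in one direction raises the genus in the other. We obtain such a bound, at level $r$, for factorizations joined by an arbitrarily long sequence of bounded local changes.

3. We join the two covers by a chain of smooth manifolds obtained from bidouble covers by replacing some Milnor fibres. Each carries two Lefschetz fibrations. Consecutive members have isomorphic $x$-fibrations or isomorphic $y$-fibrations, so $m$ and $n$ can be changed in turn while the Chern numbers stay fixed.

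We rely on the work of Calderon–Salter [CS1, CS2] and Randal-Williams [RW] on spin mapping class groups. The conjugation of fibre summands and the trading of negative twists for positive words are due to Auroux [Au]. The twist in step 1 is a braiding of the kind studied in [ADK].

Our constant $N(r)$ is not explicit. We do not prove that the surfaces in Theorem 0.1 are canonically symplectomorphic.

Section 1 describes the relations among admissible Dehn twists, and Section 2 proves the stabilization theorem. Section 3 studies the two fibrations of a bidouble cover. Section 4 constructs the intermediate manifolds, and Section 5 completes the proof.

## 1. Spin mapping class groups and their relators

In this section and the next, surfaces are real, compact, connected and oriented. The mapping class group $\mathrm{Mod}(F)$ fixes the boundary pointwise.

A framing of $F$ assigns to each oriented simple closed curve a winding number $\varphi(\gamma)\in\mathbb Z$. An $r$-spin structure assigns one in $\mathbb Z/r$; for $r=1$ this is no structure at all. If $\partial F\neq\emptyset$, every $r$-spin structure is the reduction of a framing, and we take all structures relative to the boundary. Arcs then have winding numbers too, and the relative framings form a torsor under $H^1(F,\partial F)\cong H_1(F)$.

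For a curve or an arc $\alpha$ we have
$$\varphi(t_\gamma(\alpha))=\varphi(\alpha)+\langle\alpha,\gamma\rangle\,\varphi(\gamma).\tag{1}$$
The winding numbers of the boundary curves of a subsurface add up to its Euler characteristic.

Let $G(F)\subset\mathrm{Mod}(F)$ be the stabilizer of the given structure. A curve, or its twist, is *admissible* if it is nonseparating and has winding number zero. We use the following results.

**(A)** [CS2, Theorem B and §§4–5] For a framed surface of genus at least $5$, the admissible twists generate $G(F)$. Suppose moreover that all boundary curves have negative winding number, and that $F$ is a regular neighbourhood of admissible curves meeting pairwise at most once, whose intersection graph is a tree containing $E_6$. Then the twists about these curves generate $G(F)$.

**(B)** [CS1] For a closed $r$-spin surface of genus at least $5$, the admissible twists generate $G(F)$.

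**(C)** [RW, Theorem 2.9], [CS2, §2] On a surface of genus at least $2$ with one boundary component, $r$-spin structures are classified up to $\mathrm{Mod}(F)$ by the Arf invariant if $r$ is even, and are all equivalent if $r$ is odd. On a framed surface of genus at least $5$, $G(F)$ is transitive on the nonseparating curves of a given winding number. Each such curve is met exactly once by curves of every winding number.

**(D)** [RW] For $r$-spin surfaces with boundary and of genus at least $10$, and for $i\le2$, we have $H_i(G(F))\cong H_i(\Omega_0^\infty\mathrm{MTSpin}^r(2))$. Inclusions of such surfaces induce isomorphisms in these degrees. (For $r=1$ this is due to Harer and Madsen–Weiss.)

**Lemma 1.1.** *For an $r$-spin surface $F$ of genus at least $5$, the admissible twists generate $G(F)$ and are all conjugate in it.*

*Proof.* Suppose first that $F$ has boundary. Lift the structure to a framing $\varphi$, and let $H$ be the group generated by the twists that are admissible modulo $r$. By (A), $H$ contains the stabilizer of $\varphi$. So we must show that $h\varphi\in H\varphi$ for every $h\in G(F)$. We know that $h\varphi-\varphi\in rH_1(F)$.

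By (1), twisting about $\gamma$ changes a framing $\varphi'$ by $\pm\varphi'(\gamma)[\gamma]$. A nonseparating curve can be replaced by a homologous one whose winding number differs by any prescribed even integer. To do so, apply powers of a genus one bounding pair map whose two curves each cross it once.

Let $r$ be even. At any stage we can then add $\pm r[\gamma]$, for any nonseparating $\gamma$ of even winding number. These classes generate $H_1(F)$, since a nonseparating curve of odd winding number is a band sum of two of even winding number. This settles the even case.

Let $r$ be odd. Every nonseparating curve is then homologous to an admissible one. The action of a twist on framings modulo $2$ depends only on the homology class of its curve. Hence $H$ and $\mathrm{Mod}(F)$ have the same orbits on framings modulo $2$, and we may assume that $h\varphi-\varphi\in2rH_1(F)$. Every nonseparating class has a representative of winding number $r$ or $2r$, so we can add $\pm2r[\gamma]$ at any stage. This settles the odd case.

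By (C), every admissible curve meets exactly once some curve with $\varphi=0$. The braid relation makes their twists conjugate, and the twists with $\varphi=0$ are mutually conjugate by (C).

For closed $F$, generation is (B), and conjugacy follows by removing a disc. Q.E.D.

From now on $r$ is fixed. A *word* is a word in admissible twists and their inverses, and a *relator* is a word with product $1$.

Let $\widetilde G(F)$ be the group generated by the admissible twists, subject only to the Hurwitz relations $t_\alpha t_\beta=t_{t_\alpha(\beta)}t_\alpha$. Conjugation in $\widetilde G(F)$ acts on the generators through $G(F)$. Therefore the kernel $Z(F)$ of $\widetilde G(F)\to G(F)$ is central. For $r=1$ compare Gervais [Ge].

After enlarging $F$ to a closed surface, a relator $R$ defines an achiral Lefschetz fibration over $S^2$. We define the *class* of $R$ to be
$$[R]=(\text{exponent sum of }R,\ \text{signature of the total space})\in\mathbb Z^2 .$$
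This is a homomorphism on $Z(F)$, independent of the enlargement (see [EN]). A substitution by $R$ in a Lefschetz fibration changes its Euler number and signature $(e,\sigma)$ by $[R]$.

Let $F_0$ be the neighbourhood of a chain of $4r+20$ curves, with the $r$-spin structure for which they are admissible. It has genus $2r+10$ and one boundary component. Call $F$ *large* if it has boundary and genus at least $2r+12$. By (C), every $r$-spin surface of genus at least $2r+12$ contains a copy of $F_0$.

**Proposition 1.2.** *For $F=F_0$ or $F$ large, the class map is injective on $Z(F)$. Its image is a lattice $\Lambda\subset\mathbb Z^2$ of rank two, independent of $F$.*

*Proof.* By Lemma 1.1, the exponent sum identifies $H_1(\widetilde G(F))$ with $\mathbb Z$. The central extension gives an exact sequence
$$H_2(G(F))\to Z(F)\to\mathbb Z\to H_1(G(F))\to0.\tag{2}$$

We claim that $H_2(G(F))$ is cyclic. The spectrum $\mathrm{MTSpin}^r(2)$ is the Thom spectrum of $-L^{\otimes r}$ over $\mathbb{CP}^\infty$. It has one cell in each dimension $-2,0,2,\dots$. If $u$ is the Thom class and $\xi=c_1(L)$, then $Sq^2u=ru\xi$ and $Sq^2(u\xi)=(r+1)u\xi^2$.

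In the Atiyah–Hirzebruch spectral sequence for its homotopy, the terms of total degree $1$ are $E_{-2,3}=\mathbb Z/24$ and $E_{0,1}=\mathbb Z/2$. Those of total degree $2$ are $E_{-2,4}=0$, $E_{0,2}=\mathbb Z/2$ and $E_{2,0}=\mathbb Z$. For odd $r$, the differential $d_2$ is multiplication by $\eta$ on $E_{0,1}$ and $E_{0,2}$, and is injective there. For even $r$, it maps $E_{2,0}$ and $E_{2,1}$ onto these two groups.

So $\pi_1$ is cyclic and $\pi_2$ embeds in $\mathbb Z$. Hopf's exact sequence $\pi_2\to H_2\to H_2(\pi_1)=0$ and (D) prove the claim.

Next, take a chain of $2h+1$ curves in $F_0$, with $h=r$ or $2r$. The two boundary curves of its neighbourhood have winding number $-h$, so they are admissible. The corresponding chain relator has class $(4h^2+6h,\,-2h^2-4h)$ by [EN]. These two classes are linearly independent.

Thus the signature does not vanish on the cyclic subgroup of $Z(F)$ of exponent sum zero. This proves injectivity.

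Finally, compare (2) for $F_0$ and for $F\supset F_0$. By (D), the map $Z(F_0)\to Z(F)$ is onto. Q.E.D.

We fix a basis $e_1,e_2$ of $\Lambda$, and write $|\zeta|$ for the $\ell^1$-norm in this basis. For each $\zeta\in\Lambda$ we fix a relator $R_\zeta$ on $F_0$ of class $\zeta$.

## 2. Stabilization independent of the genus

Let $\Sigma$ be a closed $r$-spin surface of genus at least $2r+12$, and let $\mathcal P$ be the monoid of positive words modulo Hurwitz moves. Relators that agree in $\mathcal P$ define Lefschetz fibrations with diffeomorphic total spaces [Ka]. We write $v^h$ for the word obtained by applying the mapping class $h$ to all curves of $v$. The group generated by the twists occurring in $v$ is its *letter group*.

**Lemma 2.1** (Auroux [Au]). *Let $u,v\in\mathcal P$, where $v$ is a relator. Then $v$ is central. We have $uv=uv^h$ for $h$ in the letter group of $u$, and $v=v^h$ for $h$ in the letter group of $v$.*

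*Proof.* Moving a letter $t$ across $v$ conjugates it by the product of $v$, which is $1$. So $v$ is central. Moving $v$ across $t$ instead gives $tv=v^tt=tv^t$, which proves the second claim. If $v=tv'$, then $v=v't$ because $v'$ has product $t^{-1}$. Hence $v^t=v'^{\,t}t=tv'=v$. Q.E.D.

A *reservoir* is a positive relator $U$ whose letter group is $G(\Sigma)$. It is invariant under $G(\Sigma)$. By Lemma 1.1, for every admissible twist $t$ there is therefore a positive word $t^*$ with $tt^*=t^*t=U$.

Let $u$ be a word with $\nu$ negative letters, and let $k>\nu$. Define $\langle u\rangle_k\in\mathcal P$ by replacing each $t^{-1}$ with $t^*$ and multiplying by $U^{k-\nu}$. This does not depend on the choices, because two choices $t^*,t^{**}$ satisfy $t^*U=t^*tt^{**}=Ut^{**}$. It is unchanged by free cancellation and by Hurwitz moves on positive subwords. For positive $u$ it equals $uU^k$.

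**Theorem 2.2.** *Let $\mathcal R$ be a finite set of relators on large $r$-spin surfaces, and let $C\ge0$. There is an integer $k=k(\mathcal R,C)$ such that the following holds for every $\Sigma$ and every reservoir $U$.*

*Let $u$ have at most $C$ negative letters. Suppose that $u'$ is obtained from $u$ by free cancellations, Hurwitz moves on positive subwords, and at most $C$ insertions of words $\iota(R)^{\pm1}$. Here $R\in\mathcal R$, and $\iota$ is any embedding of its surface in $\Sigma$ preserving the spin structure. If the classes of the inserted words add up to zero, then $\langle u\rangle_k=\langle u'\rangle_k$.*

*Proof.* Write $v\approx v'$ if $\langle v\rangle_k=\langle v'\rangle_k$ for some $k$ bounded in terms of $\mathcal R$ and $C$ alone. We use three facts.

First, suppose that two fixed words on a surface $F$ are equal in $\widetilde G(F)$. They are joined by a finite sequence of Hurwitz moves, free insertions and free cancellations. If $k$ exceeds the number of negative letters at every stage, their images under any embedding in $\Sigma$ have the same $\langle\,\cdot\,\rangle_k$. This $k$ depends neither on $\Sigma$ nor on the embedding.

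Second, let $R$ be a relator on $\Sigma$. By Lemma 2.1, $\langle R\rangle_k$ is central. It contains a factor $U$, so it also equals $\langle R^h\rangle_k$ for every $h\in G(\Sigma)$.

Third, any two spin embeddings of $F_0$ in $\Sigma$ differ by an element of $G(\Sigma)$. Indeed, their complements have equal genus, at least $2$, and equal Arf invariant when $r$ is even. So (C) applies.

By the last two facts, we may regard each $R_\zeta$ as a relator on $\Sigma$ without specifying the embedding. Let $R\in\mathcal R$ be a relator on $F$, and choose a copy of $F_0$ in $F$. Proposition 1.2 gives $R=R_{[R]}$ in $\widetilde G(F)$. It also gives $R_\zeta R_{\zeta'}=R_{\zeta+\zeta'}$ and $R_0=1$ in $\widetilde G(F_0)$.

Only finitely many of these identities are needed. If $\zeta_1,\dots,\zeta_j$ are the classes of the inserted words, we get
$$u'\approx uR_{\zeta_1}\cdots R_{\zeta_j}\approx uR_0\approx u .$$
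Q.E.D.

Since $k$ is fixed, the theorem can be applied any number of times in succession with the same $k$ reservoirs.

## 3. The basic model

Fix $b,d\ge3$. Let $\mathcal V$ be the space of pairs $(f,g)$ of binary forms in $y$ of degrees $2b,2d$. Let $\Delta\subset\mathcal V$ be the hypersurface where $fg$ has a multiple root. A point outside $\Delta$ defines a smooth curve $z^2=f$, $w^2=g$ of genus $2n+1$. We fix one such curve $\Sigma$, unbranched over $y=\infty$. We regard the roots of $f$ and of $g$ as branch points of two different *colours*.

The differential $dy/(zw)$ has four zeros, each of order $n$. It frames the complement $\Sigma^\circ$ of four small discs around them, and it defines an $n$-spin structure $\varphi$ on $\Sigma$. This is the root $\mathcal O(1)$ of $K_\Sigma=\mathcal O(n)$, so it is preserved by the monodromy of $\mathcal V\setminus\Delta$. For $\rho\mid n$, let $G_\rho$ be the stabilizer of $\varphi$ modulo $\rho$.

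Suppose a circle in the $y$-plane encloses $j$ branch points, and $\gamma$ is a closed lift covering it $\epsilon$ times. Then
$$\varphi(\gamma)=\epsilon\,(1-j/2).\tag{3}$$

At a general point of $\Delta$, two branch points collide along an arc. The vanishing cycles are the closed lifts of this arc. There are two if the colours agree and one if they differ. By (3) they have winding number zero.

A holomorphic disc in $\mathcal V$ whose boundary avoids $\Delta$ becomes transverse to $\Delta$ after a small general translation. It then defines a Lefschetz fibration and a positive word. The non-general discs have real codimension two. So the Hurwitz class of this word is independent of the translation, and it is constant under homotopies through such discs. The identification of the fibre with $\Sigma$ is ambiguous only by an element of $G_n$.

For $a,c\ge0$, let $W(a,c)$ be the word of the $x$-fibration of a cover of type $(a,b,c,d)$. By the above, it can be computed from any pair $(f,g)$ of that type whose general fibre is smooth, however singular the branch curves are. Put $U_0=W(1,1)$.

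**Lemma 3.1.** *Up to conjugating the factors by $G_n$, we have $W(a,c)=W(a-i,c-j)\,W(i,j)$.*

*Proof.* Take a pair $(pf_1,qg_1)$, where $p(x),q(x)$ have degrees $2i,2j$ and all their roots lie in a disc over which $(f_1,g_1)$ avoids $\Delta$. Outside this disc $p$ and $q$ have square roots, so there the fibration is that of $(f_1,g_1)$. Inside it we may deform $(f_1,g_1)$ to a pair independent of $x$, and we obtain the word $W(i,j)$. Q.E.D.

**Lemma 3.2.** *The letter group of $U_0$ is $G_n$. If $\gamma$ is nonseparating and $\varphi(\gamma)=j$, then $G_n$ and $t_\gamma$ generate $G_{\gcd(j,n)}$.*

*Proof.* We obtain $U_0$ from a general line in $\mathcal V$ by the base change $x\mapsto x^2$. By Zariski's theorem, its letter group contains the monodromy group of $\mathcal V\setminus\Delta$. It therefore contains the twists about all closed lifts of arcs joining two branch points.

Join all the branch points by a path that runs first through one colour and then through the other. The lifts of its segments form four chains and one further curve meeting an end of each chain. This is the configuration of [CW]. It is a tree containing $E_6$, and its neighbourhood is $\Sigma^\circ$. By (A), the letter group contains the image of $G(\Sigma^\circ)$.

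Let $H$ be any subgroup of $\mathrm{Mod}(\Sigma)$ containing this image. Consider the integer winding numbers of the nonseparating curves in $\Sigma^\circ$ whose twists lie in $H$. By (C), if one curve of a given winding number occurs, then all do. By (C) and (1), these numbers form a subgroup of $\mathbb Z$. This subgroup contains $n$, because sliding a curve across a zero of $dy/(zw)$ changes its winding number by $n$. Both assertions now follow from (B). Q.E.D.

Compare [BS, Lemma 5.18] for the second assertion. The next proposition makes the first use of both fibrations.

**Proposition 3.3.** *Let $a,b,c,d\ge3$ and $r=\gcd(m,n)$. Then $S_\tau$ is diffeomorphic to the total space of a Lefschetz fibration with word $U_0^h\,W(a-1,c-1)$, where $h\in G_r$ and the letter group of this word is $G_r$.*

*Proof.* Let $A$ be the annulus $\{1/100\le|\cdot|\le100\}$. Take a small smoothing of
$$f=p_1(x)p_2(y),\qquad g=\left(xy-x-y+\tfrac12\right)q_1(x)q_2(y).$$
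Here the $p_i,q_i$ have distinct simple roots, none in $A$, and each has exactly two roots in the inner disc.

The double cover $Y=\{z^2=f\}$ of $Q$ is simply connected, and it is trivial over $A\times A$. Identify one sheet with $A\times A$. In this sheet, the branch curve $D$ of $S\to Y$ is a small perturbation of $xy-x-y+\frac12=0$. It has four legs:
$$y\approx\tfrac12\ \ (|x|\text{ small}),\qquad x\approx\tfrac12\ \ (|y|\text{ small}),\qquad y\approx1\ \ (|x|\text{ large}),\qquad x\approx1\ \ (|y|\text{ large}).$$

We modify $D$ in this sheet only. Let the first leg turn $2i$ times around $y=0$ as $|x|$ goes from $1/50$ to $1/20$. In the same way, let the second leg turn $2j$ times around $x=0$. Call the result $D_{i,j}$.

*The surfaces $D_{i,0}$ and $D_{0,-i}$ are isotopic.* Consider the loop of smooth curves
$$xy-x-y+\tfrac12e^{\sqrt{-1}\,\theta}=0,\qquad 0\le\theta\le2\pi .$$
Along it the first two legs each turn once, while the other two stay in a small disc around $1$. Cutting off this motion along the legs gives an isotopy relative to the boundary of $A\times A$. Running through the loop twice shows that $D_{i,j}$ is isotopic to $D_{i+1,j+1}$, which proves the claim.

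Since $Y$ is simply connected, its double covers branched along $D_{i,0}$ and along $D_{0,-i}$ are diffeomorphic.

*The $x$-fibration for $D_{i,0}$.* The leg remains a graph over $x$. So the double cover is the fibre sum of $U_0$ and $W(a-1,c-1)$, reglued by a lift of the $2i$-th power of a point push.

In the fibre of $Y$, this push moves a branch point around the annulus $1/4\le|y|\le1$ of the chosen sheet. The inner circle lifts to two curves $\gamma_1,\gamma_2\subset\Sigma$, and the outer circle lifts to one curve $\gamma_3$. The regluing is therefore by $\psi^{\pm i}$, where
$$\psi=t_{\gamma_1}^2t_{\gamma_2}^2t_{\gamma_3}^{-1}.$$
We have $[\gamma_3]=[\gamma_1]+[\gamma_2]$. By (3), $\varphi(\gamma_1)=\varphi(\gamma_2)=-1$ and $\varphi(\gamma_3)=-3$. Hence (1) gives
$$\varphi(\psi^i(\alpha))=\varphi(\alpha)+i\,\langle\alpha,\gamma_3\rangle.\tag{4}$$

Take $i=m$. Then $h=\psi^{\pm m}$ lies in $G_r$. Let $\alpha$ be a closed lift of an arc that joins an inner root of $p_2$ to an outer one and crosses the annulus once. It has winding number zero and meets $\gamma_3$ once. So the letter group of $U_0^h$ contains the twist about $h(\alpha)$, whose winding number is $\pm m$. By Lemmas 3.1 and 3.2, the whole word has letter group $G_r$.

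*The $y$-fibration for $D_{0,-m}$.* The same description holds with $x$ and $y$ exchanged, and now the fibre carries an $m$-spin structure. By (4), the regluing preserves this structure. So it lies in the letter group of the other summand, by Lemmas 3.1 and 3.2. By Lemma 2.1 it can be undone, and the total space is $S_\tau$. Q.E.D.

We return to a fixed $r$, and assume only that $r\mid n$. Words on $\Sigma$ now refer to the structure $\varphi$ modulo $r$. We call $W(i,r-i)$, for $0\le i\le r$, a *row*. Its length grows with the genus, but it can be removed by steps of bounded size.

**Proposition 3.4.** *There is a finite set $\mathcal R_1$ of relators on large surfaces, depending only on $r$, with the following property. For $b,d$ large, each row can be reduced to the empty word in at most $b+d$ steps. Each step inserts one embedded relator from $\mathcal R_1^{\pm1}$ and makes free cancellations. The number of negative letters stays bounded in terms of $r$.*

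*Proof.* Choose distinct $\lambda_1,\dots,\lambda_{2r}\in(1,1.1)$, and put
$$f=f_0(y)\prod_{s\le2i}(y-\lambda_sx),\qquad g=g_0(y)\prod_{s>2i}(y-\lambda_sx).$$
Thus $2r$ branch points move with $x$, and the others are fixed.

Group the fixed points in pairs of equal colour. Set aside $q$ pairs of each colour, where $q$ is large and depends only on $r$. Number the remaining pairs $1,\dots,L$, and place the $j$-th at $4^j$ and $1.1\cdot4^j$. Place the $2q$ pairs set aside near $4^{L+1}$.

For $0\le j\le L$, let $D_j^-=\{|y|<1.5\cdot4^j\}$. Let $D_j^+$ be a thin disc along the real axis containing exactly the pairs $j+1,\dots,L$, with $D_j^+\subset D_{j-1}^+$. Set $D_{-1}^-=D_L^+=D_{L+1}^+=\emptyset$. Define
$$\Sigma_j=\text{preimage of }\mathbb P^1\setminus(D_{j-1}^-\cup D_j^+)\qquad(0\le j\le L+1),$$
$$\Sigma_j'=\text{preimage of }\mathbb P^1\setminus(D_j^-\cup D_j^+)\qquad(0\le j\le L).$$
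All of these contain the points over the $2q$ pairs set aside. So they are connected, large and of bounded topological type. Moreover $\Sigma_j'\subset\Sigma_j\cap\Sigma_{j+1}$.

The circles $|x|=2\cdot4^j$, for $0\le j\le L$, cut the base into $L+2$ regions. We identify fibres along the positive imaginary axis. The row is then a product $v_0v_1\cdots v_{L+1}$, with one factor for each region. Over the $j$-th region the fibration is trivial outside $\Sigma_j$, and $v_j$ is a word of bounded length on $\Sigma_j$.

Let $h_j$ be the monodromy along the $j$-th circle. It is the lift of a full rotation of a thin annulus containing the moving points. Hence it consists of twists about the four lifts of one boundary circle and inverse twists about the four lifts of the other. It is supported in $\Sigma_j'$.

The annulus contains $2r$ branch points. By (3), these eight curves therefore have the same winding number modulo $r$. Together they bound a subsurface of $\Sigma_j'$. So (1) shows that $h_j$ preserves the winding numbers modulo $r$ of all curves and arcs in $\Sigma_j'$. By Lemma 1.1, $h_j$ is the product of a word $\eta_j$ on $\Sigma_j'$.

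Let $\eta_{-1}$ and $\eta_{L+1}$ be empty. Then $\eta_{j-1}v_j\eta_j^{-1}$ is a relator on $\Sigma_j$. Inserting its inverse changes
$$\eta_{j-1}v_jv_{j+1}\cdots v_{L+1}\qquad\text{into}\qquad\eta_jv_{j+1}\cdots v_{L+1}.$$
After $L+2\le b+d$ such steps we reach the empty word.

It remains to check finiteness. Rescale $x$ and $y$ by $4^{-j}$. Up to homeomorphism, the configuration defining $\Sigma'_{j-1},\Sigma'_j\subset\Sigma_j$ and $v_j$ then depends only on $i$, on the colour of the $j$-th pair, and on whether $j$ is one of $0,L,L+1$. Its identification with a standard model lifts to the cover in finitely many ways, and each model has finitely many $r$-spin structures. Choosing $\eta_j$ once for each of these possibilities gives the finite set $\mathcal R_1$. Q.E.D.

## 4. Modified bidouble covers

The relators removed from a row have to be stored somewhere. We store them in Milnor fibres, where both fibrations can see them.

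For even $\mu$, let $P$ be the double cover of a disc branched at $\mu$ points. It is the neighbourhood of a chain of $\mu-1$ curves, with twists $t_1,\dots,t_{\mu-1}$. Give $P$ the unique framing for which these curves have winding number zero. The Milnor fibre of $w^2=x^\mu-y^\mu$ is a Lefschetz fibration over a disc with fibre $P$ and word
$$V=(t_1\cdots t_{\mu-1})^\mu .$$

**Lemma 4.1.** *There is an even $\mu$, depending only on $r$, for which $P$ is large and the following holds. For each $\zeta\in\{0,\pm e_1,\pm e_2\}$ there is a positive word $V_\zeta$ on $P$, admissible modulo $r$, such that:*

1. *$V_\zeta V^{-1}$ is a relator of class $\zeta$;*
2. *some letter of $V_\zeta$ has winding number exactly $r$.*

*Proof.* Fix an even $\mu_0$ for which the corresponding surface $P'$ is large, and let $V'$ be its word. The product of $V'$ is the boundary multitwist, so $V'$ is central in $\widetilde G(P')$.

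Every admissible twist $t$ is conjugate to a letter of $V'$. Therefore $t^{-1}V'$ is represented by a positive word. It follows that every element of $\widetilde G(P')$ becomes positive after multiplication by a high enough power of $V'$.

Apply this to $t_\gamma^{-1}R_\zeta$, where $\gamma$ is nonseparating of winding number $r$. For large $j$, the element $R_\zeta V'^{\,j}$ is represented by a positive word beginning with $t_\gamma$.

Take $\mu=j\mu_0$. Then $V$ contains $V'^{\,j}$ as a subsequence, so Hurwitz moves bring it to the form $V'^{\,j}V''$. Replace the first factor by the word just found. Q.E.D.

In the rest of this section, all types satisfy $r\mid m$ and $r\mid n$, and have entries at least $N_0$. The constant $N_0$ will depend only on $r$.

A *marked pair* of type $\tau$ consists of $(f,g)$ and two finite sets $Z_f,Z_g\subset\mathbb C^2$, subject to the following conditions.

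- At each point of $Z_f$, the curve $f=0$ has an ordinary $\mu$-fold point with no horizontal or vertical tangent, and $g\neq0$. The same holds with $f$ and $g$ exchanged.
- The marked points have distinct $x$-coordinates and distinct $y$-coordinates.
- Polynomials of bidegree $(a,b)$ realize arbitrary $\mu$-jets along $Z_f$, and those of bidegree $(c,d)$ do so along $Z_g$.

We require
$$|Z_f|\le\Big\lfloor\frac a{\mu+1}\Big\rfloor\Big\lfloor\frac b{\mu+1}\Big\rfloor,\qquad|Z_g|\le\Big\lfloor\frac c{\mu+1}\Big\rfloor\Big\lfloor\frac d{\mu+1}\Big\rfloor .$$
The third condition then holds on a rectangular grid, by Hermite interpolation, and hence for general sets. For given cardinalities, the marked pairs form a nonempty Zariski open subset of a vector bundle over an irreducible variety. So they form a connected manifold.

A small smoothing of a marked pair is a bidouble cover $S$. It contains two Milnor fibres over each marked point, which we call *sites*. The maximal number $J(\tau)$ of sites satisfies
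$$J(\tau)\ge\frac{ab+cd}{2(\mu+1)^2}.\tag{5}$$

Near a site, the $x$-fibration restricts to a Lefschetz fibration with fibre $P$ and word $V$. The same is true for every general linear form in $x,y$. Choose a general path of such forms from $x$ to $y$. It gives a family of embedded Lefschetz fibrations. By isotopy extension, there is an isotopy of $S$, supported near the site, carrying the local $x$-fibration to the local $y$-fibration.

To *label* a site by $\zeta\in\{0,\pm e_1,\pm e_2\}$, we identify it with the standard fibration of word $V$, cut it out, and glue in the fibration of word $V_\zeta$. By the isotopy just constructed, the result carries both an $x$-fibration and a $y$-fibration. In each of them, a subword $V$ has been replaced by $V_\zeta$.

The chain is a basis of $H_1(P)$ and consists of vanishing cycles. So the spin structure of either closed fibre restricts on $P$ to the reduction of our framing. In particular, the new letters are admissible modulo $r$ in both fibrations.

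A *modified cover* of type $\tau$ is a manifold obtained by labelling at least one site. The sum of the labels is its *total label* $\zeta\in\Lambda$. Its Euler number and signature are $(e,\sigma)(S_\tau)+\zeta$.

**Proposition 4.2.** *There are constants $N_0$ and $C_1$, depending only on $r$, for which the following hold.*

1. *If $|\zeta|<J(\tau)$, then modified covers of type $\tau$ with total label $\zeta$ exist, and they are all diffeomorphic to one manifold $M(\tau,\zeta)$.*
2. *If $\gcd(m,n)=r$, then $M(\tau,0)\cong S_\tau$.*
3. *Let $\tau'=\tau+(i,0,r-i,0)$ or $\tau'=\tau+(0,i,0,r-i)$, with $0\le i\le r$. Put $\omega=(e,\sigma)(S_{\tau'})-(e,\sigma)(S_\tau)$. Then $\omega\in\Lambda$, and*
$$M(\tau',\zeta)\cong M(\tau,\zeta+\omega)\qquad\text{whenever}\quad|\zeta|+C_1(a+b+c+d)<J(\tau).$$

*Proof.* Let $\mathcal R$ consist of $\mathcal R_1$ and the five relators $V_\zeta V^{-1}$. Let $C_1$ bound the norms of the classes in $\mathcal R_1$. Choose $C\ge C_1+4$ larger than the bound on negative letters in Proposition 3.4. Let $k=k(\mathcal R,C)$ be given by Theorem 2.2. Take $N_0$ much larger than $k$ and $\mu$, and large enough for Proposition 3.4.

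By Lemma 1.1, some $h_0\in G_r$ carries a curve of $U_0$ to a curve of winding number $r$. By Lemma 3.2, $U=U_0U_0^{h_0}$ is a reservoir.

*A normal form.* Deform the marked pair, carrying the labels along, to the form $(pf_1,qg_1)$. Here $p(x),q(x)$ have degree $4k+2$, and $(f_1,g_1)$ is a general pair having all the marked points. This is possible because $2(a-2k-1)\ge a$ and $2(c-2k-1)\ge c$.

As in Lemma 3.1, the $x$-fibration of the modified cover has word $W^\flat U_0^{2k+1}$, where $W^\flat$ contains all the sites. Some site is labelled. So the letter group of $W^\flat U_0$ is $G_r$, by Lemmas 4.1 and 3.2. By Lemma 2.1, the word equals
$$W^\flat U_0U^k.\tag{6}$$

*Proof of (1).* For existence, use $|\zeta|$ nonzero labels and one label $0$.

Given two modified covers, deform both to the same marked pair with the maximal number of sites. Their words (6) then differ only at the sites. Any two labellings with the same total are connected by the following operations:

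- creating or erasing a label $0$;
- creating or erasing two opposite labels;
- exchanging the contents of two sites;
- changing the identification used at a site.

Each operation consists of Hurwitz moves, free cancellations and at most four insertions of relators, of total class zero. By Theorem 2.2, none of them changes (6) in $\mathcal P$.

*Proof of (2).* By Proposition 3.3 and Lemma 3.1, $S_\tau$ has a fibration with word $U_0^hW^\flat U_0^{2k}$. Here $W^\flat=W(a-2k-1,c-2k-1)$ has no labelled site, and $U_0^hW^\flat$ has letter group $G_r$.

Use Lemma 2.1 to turn $U_0^{2k}$ into $U^k$. Then use the letters of $U^k$ to turn $U_0^h$ into $U_0$. This gives a word of the form (6), and we may take $W^\flat$ to come from a marked pair with at least one site. By Theorem 2.2, labelling that site by $0$ does not change the word in $\mathcal P$.

*Proof of (3).* By symmetry, suppose that $\tau'=\tau+(i,0,r-i,0)$. Take a marked pair of type $\tau$ with $J(\tau)$ sites. Adding vertical lines gives a marked pair of type $\tau'$. So $M(\tau',\zeta)$ has word
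$$W^\flat U_0\,\Omega\,U^k,$$
where $\Omega$ is a row and only $|\zeta|+1$ sites are labelled. The class of $\Omega$ is $\omega$. By Proposition 3.4 it is a sum of elements of $\Lambda$, so it lies in $\Lambda$.

Now remove $\Omega$ step by step, as in Proposition 3.4. Whenever a step inserts a relator of class $\zeta_1$, label at the same time at most $C_1$ unused sites, with total label $-\zeta_1$. The hypothesis guarantees that there are enough sites.

Each combined step has total class zero. By Theorem 2.2, it preserves $\langle\,\cdot\,\rangle_k$ of the part of the word preceding $U^k$. At the end we have the word (6) of a modified cover of type $\tau$ with total label $\zeta+\omega$. Q.E.D.

## 5. Proof of the main theorem

*Proof of Theorem 0.1.* The signature of $S_\tau$ is $-8(ab+cd)<0$, so every diffeomorphism between two covers preserves orientation. It therefore preserves $K^2$ and $\chi$. By [FM] it carries $K$ to $\pm K$, so it preserves $r$. Complex conjugation on a real member of the family reverses $K$, which lets us correct the sign.

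Conversely, let $\tau_0,\tau_1$ have entries at least $N$, the same $r$, and the same values
$$mn=\Pi,\qquad ab+cd=E.$$
Exchanging $f$ and $g$ if necessary, assume that $a\ge c$ for both.

*Step 1: a real path.* Put $N'=N-1$. We show that $\tau_0$ and $\tau_1$ are joined by a path in $\mathbb R^4$ on which $\Pi$ and $E$ are constant and all entries are at least $N'$.

Write $A=a+c$ and $B=b+d$. The conditions become
$$(A-2)(B-2)=\Pi,\qquad(a-c)(b-d)=2E-AB,$$
$$0\le a-c\le A-2N',\qquad|b-d|\le B-2N'.$$
For fixed $A,B>2N'$, the solutions form a connected set. This set is nonempty exactly when $|2E-AB|\le(A-2N')(B-2N')$. Since $AB=\Pi+2(A+B)-4$, this inequality reads
$$N'(A+B)-2N'^2\ \le\ E\ \le\ \Pi-4+2N'^2-(N'-2)(A+B).$$

Move $(A,B)$ along the hyperbola $(A-2)(B-2)=\Pi$ towards the diagonal. Then $A+B$ decreases and $\min(A,B)$ increases, so these inequalities persist. The solution of the form
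$$a-c=\theta(A-2N'),\qquad|b-d|=\theta(B-2N'),\qquad0\le\theta\le1,$$
varies continuously. Thus $\tau_0$ and $\tau_1$ are both joined to the same point with $A=B$.

Along the path we have
$$E=ab+cd\ge\tfrac12N'(a+b+c+d).\tag{7}$$

*Step 2: an integral path.* The integral types with $r\mid m$ and $r\mid n$ form a coset of the lattice generated by the steps in Proposition 4.2(3). So we can go from $\tau_0$ to $\tau_1$ by such steps and their inverses, staying within a distance of the real path that is bounded in terms of $r$. For large $N$, all types encountered have entries at least $N_0$.

For each such type $\tau$, put
$$\zeta(\tau)=(e,\sigma)(S_{\tau_0})-(e,\sigma)(S_\tau).$$
By Proposition 4.2(3), this lies in $\Lambda$.

The quantities $mn$ and $ab+cd$ differ from $\Pi$ and $E$ by at most a constant times $a+b+c+d$. The Euler number and signature are linear in these two quantities. By (7) and (5), for large $N$ we obtain
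$$|\zeta(\tau)|+C_1(a+b+c+d)\le\frac{C_2E}{N},\qquad J(\tau)\ge\frac{E}{4(\mu+1)^2},$$
where $C_2$ depends only on $r$.

If $N$ is large enough in terms of $r$, Proposition 4.2(3) therefore applies at every step. So all the manifolds $M(\tau,\zeta(\tau))$ are diffeomorphic. Since $\zeta(\tau_0)=\zeta(\tau_1)=0$, Proposition 4.2(2) gives
$$S_{\tau_0}\cong M(\tau_0,0)\cong M(\tau_1,0)\cong S_{\tau_1}.$$
Q.E.D.

*Proof of Corollary 0.2.* Choose $2l$ large odd primes, so close together that every product of $l$ of them lies in an interval $[T,1.01\,T]$, with $T$ an integer. This is possible by the prime number theorem. Let $\Pi$ be the product of all $2l$ primes, and define $E$ by $2E=\Pi+4T+1$.

Consider a factorization $\Pi=mn$ into two products of $l$ primes. The numbers $A=m+2$, $B=n+2$ and $2E-AB$ are odd, and $|2E-AB|\le0.04\,T+3$. So the equations
$$a+c=A,\qquad a-c=2E-AB,\qquad b+d=B,\qquad b-d=1$$
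define an integral type. It has $ab+cd=E$ and $r=1$, and all its entries exceed $N(1)$ when $T$ is large.

By Theorem 0.1, these covers are all diffeomorphic. They give $\frac12\binom{2l}{l}$ pairwise disjoint pairs $\{2m+1,2n+1\}$. Q.E.D.
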